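# Wild knots beyond turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kulikov proved that equivalence of wild knots in $S^3$ is strictly more complex than isomorphism of countable structures. We prove that it is strictly more complex than isomorphism of countable linear orders labelled by turbulent invariants. In fact it is not classifiable by any action of $H\wr S_\infty$, where $H$ is a Polish group with a complete left-invariant metric. For wild $n$-spheres in $S^{n+2}$ with $n\ge3$, and for continua in $S^3$, we determine the exact complexity: it is that of the complete orbit equivalence relation. The tool for this is a closed subgroup of the unitary group that has every Polish group as a quotient.

## 1. Introduction

An *$n$-knot* is a subset of $S^{n+2}$ homeomorphic to $S^n$. The $n$-knots form a Borel set in the hyperspace of $S^{n+2}$ [RN]. Write $K\approx_nK'$ if a homeomorphism of $S^{n+2}$ carries $K$ to $K'$. Borel reducibility is denoted by $\le_B$. An equivalence relation is *complete* if it is Borel bireducible with a $\le_B$-largest orbit relation of a Polish group action.

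### Previous results

Kulikov [Ku] reduced two relations to $\approx_1$: isomorphism $\cong$ of countable linear orders, and the turbulent relation $E^*$ on $(S^1)^{\mathbb N}$ given by $|x_n-y_n|\to0$. By Hjorth's theorem [H], it follows that $\cong\ <_B\ \approx_1$. This remains the best lower bound I know of, and it is the one quoted in the recent paper [IW]. I know of no completeness theorem for knots in any dimension.

Zielinski [Z] proved that homeomorphism of compact metric spaces is complete, using infinite-dimensional spaces. Chang and Gao [CG] showed that homeomorphism of finite-dimensional continua is strictly above $\cong$, leaving its exact complexity open.

### New results

A Polish group is *CLI* if it has a compatible complete left-invariant metric. All locally compact and all solvable Polish groups are CLI. Put $H\wr S_\infty=H^{\mathbb N}\rtimes S_\infty$.

A *labelled order* is a linear order on $\mathbb N$ together with labels $u_i\in[0,1]^{\mathbb N}$, $i\in\mathbb N$. Two labelled orders are $\cong_{c_0}$-equivalent if some order isomorphism $\sigma$ satisfies $u_i-u'_{\sigma i}\in c_0$ for every $i$. Embedding the circle in the square and using constant labels gives $(\cong)\times E^*\le_B\ \cong_{c_0}$.

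**Theorem A.**

1. $\cong_{c_0}\ \le_B\ \approx_1$.
2. If $H$ is CLI, then $\approx_1$ is not Borel reducible to the orbit relation of any Borel action of $H\wr S_\infty$. This already holds for a family of knots with homeomorphic complements.

In particular, $\cong_{c_0}\ <_B\ \approx_1$.

The last assertion follows because $\cong_{c_0}$ is the restriction of an orbit relation of $c_0\wr S_\infty$. Kulikov's non-classification theorem is the case $H=1$ of (2). His two reductions cannot give (2), since both of his relations lie below $\cong_{c_0}$.

**Theorem B.** For every $n\ge3$, the relation $\approx_n$ is complete. So are homeomorphism and ambient homeomorphism of continua in $S^3$.

**Theorem C.** There is a closed subgroup of the unitary group $U(\ell^2)$ that has every Polish group as a topological quotient. This group is also isomorphic to a closed subgroup of $\ell^1\rtimes S_\infty$.

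Theorem C answers Kechris's question whether every Polish group is a quotient of a closed subgroup of $U(\ell^2)$. The abelian case is due to Gao and Pestov [GP]. Ding [D] constructed the first Polish group having all Polish groups as quotients; see also [DLP].

By Theorem C and the Mackey–Hjorth theorem [G, Theorem 3.5.2], every orbit relation reduces to an action of $\ell^1\rtimes S_\infty$. Thus Theorem A(2) becomes false if wreath products are replaced by arbitrary semidirect products.

I do not determine whether $\approx_1$ or $\approx_2$ is complete.

Sections 3–4 prove Theorem A. Sections 5–8 are independent of them and prove Theorems B and C. We use two results of [BK, 5.2.1 and 2.6.6]: a Borel action of a Polish group is continuous for a suitable Polish topology, and it embeds in a Borel way into a continuous action on a compact metrizable space.

## 2. Moving points and balls

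A family of sets is *null* if, for each $\varepsilon>0$, only finitely many members have diameter greater than $\varepsilon$. Homeomorphisms of $\mathbb R^d$ whose supports form a null family of disjoint compact sets combine to a homeomorphism.

In particular, consider a null, locally finite family of disjoint arcs in an open set $\Omega\subset\mathbb R^d$. Using disjoint connected neighbourhoods, we can *push* the initial point of every arc to its terminal point. The resulting homeomorphism preserves orientation and is the identity outside $\Omega$.

For a round ball $B$, let $2B$ be the concentric ball of twice the radius. A *homothety* is a map $x\mapsto\lambda x+v$ with $\lambda>0$.

**Lemma 1.** Let $\Phi:\Omega\to\Omega'$ be an orientation-preserving homeomorphism between open subsets of $\mathbb R^d$. Let $(B_i)$ and $(B_i')$ be null families of closed round balls such that the $2B_i\subset\Omega$ are disjoint and the $2B_i'\subset\Omega'$ are disjoint. Suppose $\Phi$ maps the centre of $B_i$ to that of $B_i'$. After composing with homeomorphisms supported in these doubled balls, we may assume that $\Phi$ maps each $B_i$ onto $B_i'$ by a homothety.

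*Proof.* Shrink $B_i$ radially inside $2B_i$ until its image lies in the interior of $2B_i'$. Then apply the disc theorem: two orientation-preserving locally flat embeddings of a closed $d$-ball in an open $d$-ball differ by a compactly supported homeomorphism. That theorem follows from the stable homeomorphism theorem, which is classical for $d\le3$ and due to Kirby [Ki] and Quinn [Q] in higher dimensions. ∎

## 3. Knots from coloured sequences

Let $\mathbb D$ be the closed unit disc and $\mathbb T=\partial\mathbb D$. A *coloured sequence* is a sequence $\xi=(t_n,q_n)_{n\in\mathbb N}$ with $t_n\in\mathbb T$ and $q_n$ an odd prime. Following the idea of [Ku], we tie a small knot of type $q_n$ near $t_n$. We use a model in which reparametrizing the circle and permuting the summands are both easy.

### The construction

View $S^3\subset\mathbb C^2$, and let $p_0:S^3\to\mathbb D$ be the first coordinate. Identify $p_0^{-1}(\mathbb T)$ with $\mathbb T$, and its complement with $\operatorname{int}\mathbb D\times S^1$.

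Let $E_q$ be the exterior of the $(2,q)$ torus knot. Identify $\partial E_q$ with $\mathbb T\times S^1$, the first factor being the longitude and the second the meridian. Since the longitude is null-homologous, this identification extends to a map $\kappa_q:E_q\to\mathbb D\times S^1$. This map has degree one, so it is onto.

Choose, in a Borel way, roots of unity $\tilde t_n$ with $|\tilde t_n-t_n|<2^{-n}$. We will choose radii with $\rho_0\le1/10$ and $0<\rho_{n+1}\le\rho_n/10$. Let $\Delta_n$ be the closed disc with centre $(1-3\rho_n)\tilde t_n$ and radius $\rho_n$, and put
$$L_n=\{z\in\mathbb D:|z-\tilde t_n|\le6\rho_n\}.$$
The half-disc $L_n$ contains $2\Delta_n$ and misses $2\Delta_i$ for $i<n$.

Form $M_n$ from $S^3$ by replacing $\Delta_i\times S^1$ with $E_{q_i}$ for $i<n$, gluing by the homothety $\mathbb D\to\Delta_i$. Form $M$ by making all the replacements. The maps $\kappa_q$ give surjections $r_n:M\to M_n$ and $p_n:M_n\to\mathbb D$, and $p=p_nr_n$ is independent of $n$.

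Give $M^\circ=M\setminus\mathbb T$ its manifold topology. As neighbourhoods of $t\in\mathbb T$, take the sets $p^{-1}(V)$ with $V$ a neighbourhood of $t$ in $\mathbb D$. Then $M$ is compact Hausdorff and each $r_n$ is continuous.

The set $p_n^{-1}(L_n)$ is a 3-ball. So is $p_{n+1}^{-1}(L_n)$. Indeed, replacing only $\Delta_n\times S^1$ produces the meridional filling of $E_{q_n}$, which is $S^3$, and the part over $\overline{\mathbb D\setminus L_n}$ is a tame ball in it. Hence there is a homeomorphism $M_{n+1}\to M_n$ that is the identity outside these two balls. Composing gives homeomorphisms $e_n:M_n\to M_0=S^3$.

Given $e_n$, choose $\eta_n>0$, with $\eta_n\le\eta_{n-1}/2$ if $n>0$, such that
$$|e_na-e_nb|\le4\eta_n\ \Longrightarrow\ |p_na-p_nb|\le2^{-n}.$$
Then choose $\rho_n$ so small that $e_n(p_n^{-1}L_n)$ has diameter at most $\eta_n$. Make every choice at stage $n$ depend only on $(\tilde t_i,q_i)_{i\le n}$.

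The surjections $e_nr_n$ converge uniformly to a continuous surjection $e:M\to S^3$, with $|e-e_nr_n|\le2\eta_n$. Suppose $ea=eb$. The choice of $\eta_n$ gives $pa=pb$. If this point is in $\mathbb T$, then $a=b$. Otherwise it lies outside $\bigcup_{m\ge n}L_m$ for some $n$. Over the complement of that union, $e=e_nr_n$ is injective, so again $a=b$.

Thus $e$ is a homeomorphism, and $K_\xi=e(\mathbb T)$ is a knot. The map $\xi\mapsto K_\xi$ is Borel, being the limit of the countably valued Borel maps $\xi\mapsto e_n(\mathbb T)$.

### Equivalences and invariants

**Lemma 2.** Suppose $h\in\operatorname{Homeo}_+(\mathbb T)$ and $\sigma\in S_\infty$ satisfy $q'_{\sigma n}=q_n$ and $|h(t_n)-t'_{\sigma n}|\to0$. Then $K_\xi\approx_1K_{\xi'}$.

*Proof.* Extend $h$ radially. Let $a_n$ be the image of the centre of $\Delta_n$, and let $b_n$ be the centre of $\Delta'_{\sigma n}$. Each sequence has distinct moduli tending to 1, and $|a_n-b_n|\to0$.

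Push the $a_n$ along a null family of circular arcs to make their arguments distinct. Then push them radially to modulus $1-2^{-n-1}$. Separately, do the same for the $b_n$. The two resulting sequences differ by a push along a null family of disjoint circular arcs.

With Lemma 1, this gives a homeomorphism $\Phi$ of $\mathbb D$ mapping each $\Delta_n$ onto $\Delta'_{\sigma n}$ by a homothety. Use $\Phi\times\mathrm{id}$ outside the inserted knot exteriors and the identity on each exterior. This defines a homeomorphism $M^\circ\to M'^\circ$ covering $\Phi$, which therefore extends to $(M,\mathbb T)\to(M',\mathbb T)$. ∎

If $q_n=q_n'$ for all $n$, a radial reparametrization and a twist of the *open* disc match the centres of the $\Delta_n$ with those of the $\Delta_n'$. The same lifting then shows that the two knot complements are homeomorphic.

For a set $Q$ of odd primes, let $\operatorname{Lim}_Q(\xi)$ be the set of limits of infinite subsequences of $(t_n)_{q_n\in Q}$.

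**Lemma 3.** If $K_\xi\approx_1K_{\xi'}$, there is a homeomorphism of $\mathbb T$ carrying $\operatorname{Lim}_Q(\xi)$ onto $\operatorname{Lim}_Q(\xi')$ for every $Q$.

*Proof.* Let $\mathrm{Dih}_q$ be the dihedral group of order $2q$. It suffices to show that $t\in\operatorname{Lim}_Q(\xi)$ is equivalent to the following topological property of $(M,\mathbb T,t)$:

> For every open neighbourhood $U$ of $t$, there are $q\in Q$ and a homomorphism $\pi_1(M^\circ)\to\mathrm{Dih}_q$ under which the fundamental group of some component of $U\cap M^\circ$ has nonabelian image.

The group $\pi_1(E_q)=\langle a,b\mid a^2=b^q\rangle$ maps onto $\mathrm{Dih}_q$. For an odd prime $r\ne q$, every homomorphism $\pi_1(E_r)\to\mathrm{Dih}_q$ has abelian image. Otherwise it is onto a centreless group, so it kills the central element $b^r$. Then it kills $b$, a contradiction. An abelian image is generated by the image of the meridian.

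Let $V\subset\operatorname{int}\mathbb D$ be an open topological disc containing every $\Delta_n$ that it meets. By van Kampen's theorem, $\pi_1(p^{-1}V)$ is the free product of the groups $\pi_1(E_{q_n})$, $\Delta_n\subset V$, amalgamated along the common meridian subgroup $\langle\mu\rangle$. If $V$ contains no $\Delta_n$, it is just $\langle\mu\rangle$.

If $t\in\operatorname{Lim}_Q(\xi)$, every $U$ contains an inserted $E_{q_n}$ with $q_n\in Q$. Map that factor of $\pi_1(M^\circ)$ onto $\mathrm{Dih}_{q_n}$, and extend over the other factors through their abelianizations.

If $t\notin\operatorname{Lim}_Q(\xi)$, take a small annular sector around $t$ that misses all $2\Delta_n$ with $q_n\in Q$ and whose frontier contains no centre. Shrink each $\Delta_n$ inside $2\Delta_n$ until it misses this frontier, and pull the sector back by the resulting homeomorphism. We obtain a neighbourhood of $t$ whose intersection with $\operatorname{int}\mathbb D$ is a disc $V$ as above, containing no colour from $Q$. For $q\in Q$, every image of $\pi_1(p^{-1}V)$ in $\mathrm{Dih}_q$ is generated by the image of $\mu$. ∎

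### Proof of Theorem A(1)

Identify $\mathbb T$ with $\mathbb R\cup\{\infty\}$. Given a labelled order $(\prec,(u_i))$, let $J_i$ be the open interval of length $2^{-i}$ with left endpoint $\sum_{j\prec i}2^{-j}$. These intervals are disjoint, are ordered according to $\prec$, and have dense union in $[0,2]$. Let $\iota_i$ be the increasing affine map from $[0,1]$ onto the closed middle third $I_i$ of $J_i$.

Fix distinct odd primes $a$, $b_r$ for $r\in\mathbb Q\cap[0,1]$, and $c_m$ for $m\in\mathbb N$. Let $\xi$ list, in a fixed manner:

- infinitely many copies of $(\infty,a)$;
- infinitely many copies of $(\iota_i(r),b_r)$ for each $i,r$;
- one copy of $(\iota_i(u_i(m)),c_m)$ for each $i,m$.

Suppose $\sigma$ witnesses equivalence of two labelled orders. The increasing affine maps $J_i\to J'_{\sigma i}$ extend to a homeomorphism of $\mathbb T$. It matches the terms of the first two kinds exactly. For the third kind, the errors are $\frac13\,2^{-\sigma i}|u_i(m)-u'_{\sigma i}(m)|$. Only finitely many exceed a given $\varepsilon$, so Lemma 2 applies.

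Conversely, suppose the knots are equivalent, and take $h$ from Lemma 3. The colour $a$ gives $h(\infty)=\infty$. For $Q=\{b_r\}_r$, the nondegenerate components of $\operatorname{Lim}_Q(\xi)$ are the $I_i$. Hence $hI_i=I'_{\sigma i}$ for a permutation $\sigma$. The individual colours $b_r$ give $h\iota_i=\iota'_{\sigma i}$. Thus $h$ is increasing and $\sigma$ is an order isomorphism.

Finally, the colours $c_m$ show that $u_i$ and $u'_{\sigma i}$ have the same limit points along every infinite set of indices. By compactness, their difference tends to zero. ∎

## 4. Proof of Theorem A(2)

The argument combines ideas from turbulence [H] and from the obstruction to CLI actions in [LP].

For $x\in X=\mathbb R^{\mathbb N}\subset\mathbb T^{\mathbb N}$, let $K_x$ be the knot obtained by colouring $x_n$ with the $n$th odd prime. These knots have homeomorphic complements.

Let $G$ be the Polish group of convergent sequences in $\operatorname{Homeo}_+(\mathbb R)\le\operatorname{Homeo}_+(\mathbb T)$, with the topology of uniform convergence. It acts coordinatewise on $X$. Lemma 2 gives $K_{gx}\approx_1K_x$. Lemma 3 gives
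$$K_x\approx_1K_y\ \Longrightarrow\ x\text{ and }y\text{ converge in }\mathbb T\text{ along the same subsequences.}\tag{1}$$

Suppose $W=H\wr S_\infty$ acts continuously on a Polish space $Y$, and $f:X\to Y$ is Borel with
$$K_x\approx_1K_y\iff f(y)\in Wf(x).$$
We derive a contradiction.

Let $\Gamma\le G$ be the countable group of eventually constant sequences of piecewise linear maps with finitely many pieces and rational coefficients. Let $T(N,\delta)$ consist of those $\gamma\in\Gamma$ for which every $\gamma_i$ is supported in $[-\delta,\delta]$ and $\gamma_i=\mathrm{id}$ for $i<N$. Every neighbourhood of $1_G$ contains some $T(0,\delta)$.

A *box* is a subset of $X$ obtained by restricting an initial segment of coordinates to nonempty open intervals. The remaining coordinates are *free*. Diameters in $X$ and $W$ refer to fixed complete metrics.

The next lemma is a form of Hjorth's orbit continuity lemma.

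**Lemma 4.** There is a $\Gamma$-invariant dense $G_\delta$ set $C\subset X$ such that:

1. $f|C$ is continuous.
2. For $\gamma\in\Gamma$ and open $Q\subset W$, the set $\{x\in C:f(\gamma x)\in Qf(x)\}$ is open in $C$.
3. For every neighbourhood $O$ of $1_W$ and nonempty open $U_0\subset X$, there are a box $U\subset U_0$ and a neighbourhood $V$ of $1_G$ such that $f(\gamma x)\in Of(x)$ whenever $x\in U\cap C$ and $\gamma\in V\cap\Gamma$.

*Proof.* It suffices to treat $Q,O,U_0$ from countable bases. The first two properties follow from the Baire property of analytic sets.

For the third, take an open $O_1\ni1$ with $O_1O_1^{-1}\subset O$, and a dense sequence $(w_i)$ in $W$. The analytic sets
$$A_i=\{(g,x):f(x)\in O_1w_if(g^{-1}x)\}$$
cover $G\times X$. Some $A_i$ is therefore comeagre in a nonempty open set $P\subset G\times U_0$. Choose a nonempty open $R\subset G$, a box $U$, and a neighbourhood $V$ of $1_G$ such that $(\gamma g,\gamma x)\in P$ for all $\gamma\in V$, $g\in R$, $x\in U$.

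Fix $\gamma\in V$. For comeagrely many $(g,x)\in R\times U$, both $(g,x)$ and $(\gamma g,\gamma x)$ lie in $A_i$. This implies $f(\gamma x)\in Of(x)$. By Kuratowski–Ulam, that inclusion holds for comeagrely many $x\in U$. Remove the countably many exceptional meagre sets and their $\Gamma$-translates. ∎

Write $C=\bigcap_nC_n$ with each $C_n$ open and dense. The key step replaces the small moves in Lemma 4(3) by moves of a fixed size.

**Lemma 5.** For every neighbourhood $O$ of $1_W$ and nonempty open $U\subset X$, there are a box $U'\subset U$ and $N$ such that
$$f(\tau x)\in Of(x)\qquad(x\in U'\cap C,\ \tau\in T(N,1)).$$

*Proof.* Let $W_0$ be the open subgroup whose permutations fix $0,\dots,k-1$. The projection $\pi:W_0\to H^k$ is a continuous homomorphism. Choose a complete right-invariant metric $d$ on $H^k$, and put
$$O_n=\{w\in W_0:d(\pi w,1)<2^{-n}\}.$$
These sets are open and symmetric. We choose $k$ so that $O$ contains some $O_n$.

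We construct boxes $B_n$, numbers $\delta_n>0$, and elements $\beta_n\in\Gamma$ with these properties:

- (a) $f(\tau x)\in O_nf(x)$ for $x\in B_n\cap C$ and $\tau\in T(0,2\delta_n)$.
- (b) All but finitely many coordinates of $\beta_n$ map $[-1,1]$ into $[-\delta_n,\delta_n]$.
- (c) $\beta_{n+1}\beta_n^{-1}\in T(0,2\delta_n)$.
- (d) The sets $U_n=\beta_n^{-1}B_n$ satisfy $\overline{U_{n+1}}\subset U_n\cap C_n$ and $\operatorname{diam}U_{n+1}<2^{-n}$.

Apply Lemma 4(3) to $O_0$ to obtain $B_0\subset U$ and $V$, and choose $\delta_0$ with $T(0,2\delta_0)\subset V$. Let $\gamma$ multiply the free coordinates of $B_0$ by a rational $\lambda<1$ so close to 1 that $\gamma\in V$. A large power $\beta_0$ of $\gamma$ satisfies (b). Since $\gamma$ preserves $B_0\cap C$, we have $U_0=B_0$ and
$$f(\beta_0x)\in W_0f(x)\qquad(x\in U_0\cap C).$$

At the next stage, use Lemma 4(3) to choose $B_{n+1}\subset B_n$ and $\delta_{n+1}$ satisfying (a), with $\beta_n^{-1}B_{n+1}$ as small as (d) requires. Choose $\gamma\in T(0,2\delta_n)$ that acts only on the free coordinates of $B_{n+1}$ and maps $[-\delta_n,\delta_n]$ into $[-\delta_{n+1},\delta_{n+1}]$ in each of them. Put $\beta_{n+1}=\gamma\beta_n$. Since $\gamma$ preserves $B_{n+1}$, all four conditions hold.

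Let $x_*\in\bigcap U_n\subset C$. By (a) and (c), we can write $f(\beta_nx_*)=u_nf(x_*)$ with $u_0\in W_0$ and $u_{n+1}\in O_nu_n$. The sequence $\pi(u_n)$ is $d$-Cauchy, so it converges. Consequently, for some large $n$,
$$u_n^{-1}O_n^3u_n\subset O.$$

By Lemma 4(2), there is a box $U'$ with $x_*\in U'\subset U_n$ such that $f(\beta_nx)\in O_nu_nf(x)$ for all $x\in U'\cap C$. Choose $N$ so that all coordinates from $N$ onward are free in $U'$ and satisfy (b).

Let $x\in U'\cap C$ and $\tau\in T(N,1)$. Then $\tau x\in U'\cap C$ and $\beta_n\tau\beta_n^{-1}\in T(0,\delta_n)$. Hence
$$f(\tau x)\in u_n^{-1}O_nf(\beta_n\tau x)\subset u_n^{-1}O_n^2f(\beta_nx)\subset u_n^{-1}O_n^3u_nf(x)\subset Of(x).\qquad∎$$

To finish, we construct nonempty open sets $U_n\subset X$ and $Q_n\subset W$, and elements $\tau_n\in\Gamma$ acting on only finitely many coordinates, such that
$$f(\tau_nx)\in Q_nf(x)\qquad(x\in U_n\cap C).\tag{2}$$
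Start with $U_0=X$, $Q_0=W$, $\tau_0=1$.

Given stage $n$, choose $x\in U_n\cap C$ and $w\in Q_n$ with $f(\tau_nx)=wf(x)$. Choose an open $O\ni1$ such that $Q_{n+1}=O^2w$ has diameter less than $2^{-n}$ and closure inside $Q_n$. By Lemmas 4(2) and 5, there are a box $U$ and a number $N$ such that:

- $\overline U\subset U_n$;
- $U$ and $\tau_nU$ lie in $C_n$ and have diameter less than $2^{-n}$;
- $f(\tau_nz)\in Owf(z)$ for $z\in U\cap C$;
- $\tau_nU$ and $N$ satisfy the conclusion of Lemma 5 for $O$.

Choose a free coordinate $i_n\ge N$ of $U$, larger than all earlier $i_m$, on which $\tau_n$ is trivial. Let $\tau\in T(N,1)$ act only on this coordinate and send $0$ to $(-1)^n/2$. Put $\tau_{n+1}=\tau\tau_n$ and
$$U_{n+1}=\{z\in U:|z_{i_n}|<2^{-n},\ |(\tau z)_{i_n}-(-1)^n/2|<2^{-n}\}.$$
Then (2) holds at stage $n+1$, and $\tau_{n+1}U_{n+1}\subset\tau_nU$.

The sets $U_n$, $\tau_nU_n$ and $Q_n$ shrink to points $x\in C$, $y\in C$ and $w\in W$. Since $\tau_nx\to y$ within $C$, (2) and continuity give $f(y)=wf(x)$. But $x_{i_n}\to0$, while $y_{i_n}$ has the two limit points $\pm1/2$. This contradicts (1) and proves Theorem A. ∎

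## 5. A group covering all Polish groups

We complete a free group with respect to a norm that counts uncancelled letters. This is in the spirit of Graev metrics and of [D]. The new feature is that our norm is the $\ell^1$-norm of a cocycle.

Let $F$ be free on letters $s_{k,n}$, where $0\le k\le n$. Call $k$ the *level* $\operatorname{lv}(s)$ and $n$ the *height* $\operatorname{ht}(s)$ of $s=s_{k,n}$. Let $F_n$ be generated by the finitely many letters of height at most $n$, with $F_{-1}=1$. Let $r_n:F\to F_n$ kill all other letters. Define
$$N_k=\langle\,yty^{-1}: t\text{ is a letter of some level }l>k,\ y\in F_{l-1}\,\rangle.$$
These subgroups decrease, and $N_{-1}=F$. Directly from the definition,
$$F_k\text{ normalizes }N_k,\qquad r_k(N_k)=1,\qquad r_n(N_k)\subset N_k.\tag{3}$$

For $k\ge0$, let $\ell_k(w)$ be the least $r$ for which
$$w=u_0a_1u_1\cdots a_ru_r,$$
with $u_i\in N_k$ and each $a_i$ a letter or its inverse.

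Let $\Omega_k$ be the disjoint union, over the letters $s$ of level at most $k$, of the $F$-sets $F/N_{\max(k,\operatorname{ht}s)}$. Write $e_{k,s}\in\ell^1(\Omega_k)$ for the basis vector at the identity coset of the summand indexed by $s$. Define $c_k:F\to\ell^1(\Omega_k)$ by
$$c_k(uv)=c_k(u)+u\,c_k(v),\qquad c_k(s)=\begin{cases}e_{k,s}&\text{if }\operatorname{lv}s\le k,\\0&\text{otherwise.}\end{cases}$$

The cocycle $c_k$ vanishes on $N_k$. Indeed, let $u=yty^{-1}$ be a generator, with $\operatorname{lv}t=l>k$. Then $c_k(u)=c_k(y)-u\,c_k(y)$. The vector $c_k(y)$ is supported on cosets $y'N_m$ with $y'\in F_{l-1}$ and $m<l$, and $u$ fixes all such cosets.

**Lemma 6.** For every $w\in F$ we have $\ell_k(w)=\|c_k(w)\|_1$. Moreover, $w$ is a product of conjugates $yt^{\pm1}y^{-1}$ of letters with the following property. For each $k$, at most $\ell_k(w)$ factors have $\operatorname{lv}t=k$, and in those factors $y\in F_{k-1}$ has word length at most $\ell_k(w)$.

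*Proof.* Write $w=a_1\cdots a_m$ in reduced form. The *gaps* of a set $P\subset\{1,\dots,m\}$ are the maximal intervals of its complement. Call $P$ *$k$-admissible* if the product over each gap lies in $N_k$.

For large $k$, only the full set is $k$-admissible, because $F_k\cap N_k=1$. Call it $P_k$. Working downward, let $P_k$ be a minimal $k$-admissible subset of $P_{k+1}$. In particular, $P_{-1}=\varnothing$.

Put $\theta_k(p)=a_1\cdots a_{p-1}c_k(a_p)$. This is zero if $\operatorname{lv}a_p>k$, and is a signed basis vector otherwise. These terms sum to $c_k(w)$, and their sum over each gap of $P_k$ is zero.

Suppose $p<q$ and $\theta_k(p)=-\theta_k(q)\ne0$. Then $a_q=a_p^{-1}$. Equality of the two cosets, together with the normalization in (3), gives
$$a_p\cdots a_q\in N_{\max(k,\operatorname{ht}a_p)}\subset N_k.$$
If both positions belonged to $P_k$, we could delete $P_k\cap[p,q]$, contrary to minimality. Minimality also excludes letters of level greater than $k$. So the terms indexed by $P_k$ are nonzero and do not cancel. It follows that
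$$\ell_k(w)\le|P_k|=\|c_k(w)\|_1\le\ell_k(w),$$
where the last inequality comes from the cocycle identity.

Next, if $p\in P_k\setminus P_{k-1}$, then $a_p$ has level $k$ or height less than $k$. Otherwise $a_p=s^{\pm1}$ with $\operatorname{lv}s<k\le\operatorname{ht}s$, so the $s$-components of $c_k$ and $c_{k-1}$ coincide. Let $I$ be the gap of $P_{k-1}$ containing $p$. Then the $s$-component of
$$\sum_{q\in I}\theta_k(q)=\sum_{q\in I\cap P_k}\theta_k(q)$$
vanishes. This contradicts the absence of cancellation.

Call $p\in P_k\setminus P_{k-1}$ *principal* if $a_p$ has level $k$, and *auxiliary* otherwise. We claim that the product of the auxiliary letters over each gap $I$ of $P_{k-1}$ is 1. Use downward induction on $k$. By the induction hypothesis, only positions in $I\cap P_k$ contribute. Their auxiliary product is the image under $r_{k-1}$ of the whole product over $I$. That product lies in $N_{k-1}$, so its image is 1.

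The case $k=0$ of the claim gives
$$w=\prod_{p\text{ principal}}y_pa_py_p^{-1},$$
where $y_p$ is the product of the auxiliary letters before $p$. If $p$ is principal of level $k$, then $p\in P_k$. By the claim, only auxiliary positions in $P_k$ contribute to $y_p$. There are at most $\ell_k(w)$ of them, and their letters have height less than $k$. ∎

Put $Y_k=F/N_k$ for $k\ge0$, with base point $o_k=N_k$ and the invariant integer-valued metric
$$d_k(uo_k,vo_k)=\ell_k(u^{-1}v).$$
The group $F$ acts faithfully on $Y=\bigsqcup_kY_k$. Let $\bar F$ be its closure in $\operatorname{Sym}(Y)$. By (3), $N_m$ fixes $wo_k$ whenever $m\ge k$ and $w\in F_m$. Hence the stabilizers $\bar N_k$ of the points $o_k$ form a neighbourhood base at the identity of $\bar F$.

The values $c_k(w)$, $\ell_k(w)$ and $r_k(w)$ depend only on $wo_k$. So these functions extend to locally constant functions on $\bar F$. For $b\in\{2,3\}$, put
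$$\|\sigma\|_{(b)}=\sum_kb^{-k}\ell_k(\sigma),\qquad\Lambda_b=\{\sigma\in\bar F:\|\sigma\|_{(b)}<\infty\}.$$
Note that $\Lambda_2\subset\Lambda_3$.

**Lemma 7.** The metric $\|\sigma^{-1}\tau\|_{(b)}$ makes $\Lambda_b$ a Polish group in which $F$ is dense. This group is isomorphic to closed subgroups of both $\ell^1\rtimes S_\infty$ and $U(\ell^2)$.

*Proof.* The map $\sigma\mapsto((b^{-k}c_k(\sigma))_k,\sigma)$ identifies $\Lambda_b$ with a subgroup of the Polish group $\ell^1(\bigsqcup_k\Omega_k)\rtimes\bar F$. The subgroup is closed because every $c_k$ is continuous. Its topology is given by the stated metric, since $\|\sigma\|_{(b)}<b^{-k}$ implies $\sigma\in\bar N_k$. Also, $\bar F$ is closed in $\operatorname{Sym}(\bigsqcup_k\Omega_k)$, because that set is a union of copies of the $Y_m$ and contains a copy of each.

By (3), $\ell_k(r_n\sigma)\le\ell_k(\sigma)$. If $\sigma o_k=wo_k$ with $w\in F_n$, then (3) also gives $r_n(\sigma)o_k=wo_k$. Thus $\ell_k(\sigma^{-1}r_n\sigma)$ is at most $2\ell_k(\sigma)$, and it is zero for large $n$. Dominated convergence gives $r_n\sigma\to\sigma$ in $\Lambda_b$.

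Finally, the kernel $e^{-\|v-w\|_1}$ on $\ell^1$ is positive definite. Hence $e^{-\|\sigma\|_{(b)}}$ is a continuous positive definite function that determines the topology of $\Lambda_b$. Its GNS representation is a topological embedding into $U(\ell^2)$. The image is closed because $\Lambda_b$ is Polish. ∎

Call $yt^{\pm1}y^{-1}$ *$k$-basic* if $t$ is a letter of level $k$ and $y\in F_{k-1}$ has length at most $3^k$. Lemma 6 has the following consequence.

> **(4)** If $w\in F$ and $\|w\|_{(3)}<3^{-m}$, then $w$ is a product of $k$-basic elements with $k>m$, with at most $3^k$ factors for each $k$.

Now let $G$ be any Polish group. Put $|g|=d(1,g)$ for a compatible left-invariant metric $d$. We define a homomorphism $\pi:F\to G$ by recursion on levels, sending the letters of level $k$ onto a dense subset of a symmetric open neighbourhood $U_k$ of $1_G$.

Take $U_0=G$. For $k\ge1$, the restriction $\pi|F_{k-1}$ is already defined. Only finitely many conjugators occur in $k$-basic elements, so we can choose $U_k$ small enough that
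$$|\pi(u)|\le6^{-k}\quad\text{for every $k$-basic }u.\tag{5}$$
We remain free to shrink $U_k$ further in a way depending on $\pi|F_{k-1}$.

**Lemma 8.** The map $\pi$ extends to a continuous homomorphism $\Lambda_3\to G$, and $\pi(\Lambda_2)=G$.

*Proof.* By (4) and (5), $\|w\|_{(3)}<3^{-m}$ implies $|\pi(w)|\le\sum_{k>m}2^{-k}=2^{-m}$. So $\pi$ is continuous on the dense subgroup $F$. It extends because Polish groups are complete in their two-sided uniformity.

A letter $t$ of level $k$ satisfies $\|t\|_{(2)}\le2^{1-k}$. Thus the closure of the image of any identity neighbourhood in $\Lambda_2$ contains some $U_k$. Consequently, closed nowhere dense subsets of $G$ have nowhere dense preimages in $\Lambda_2$. By the Baire category theorem, $\pi(\Lambda_2)$ is nonmeagre. It is an analytic subgroup, so it is open by Pettis's theorem. It is also dense, so it equals $G$. ∎

Continuous surjective homomorphisms of Polish groups are open. Lemmas 7 and 8 therefore prove **Theorem C**, with the group $\Lambda_2$. ∎

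## 6. Encoding an action

Let $G$ act continuously on a nonempty compact metrizable space $X$. It acts continuously and isometrically on $C(X)$ by $(gf)(x)=f(g^{-1}x)$. Limits over a countable set are taken along the cofinite filter.

**Lemma 9.** We can choose $\pi$ as above, a continuous action of $\bar F$ on a countable discrete set $A$, and a dense family $(f_z)_{z\in A}$ in $C(X,[0,1])$, such that
$$\lim_{z\in A}\|f_{\sigma z}-\pi(\sigma)f_z\|_\infty=0\qquad(\sigma\in\Lambda_3).\tag{6}$$

*Proof.* Consider pairs $z=(j,y)$, where $j\in\mathbb N$ and $y=a_m\cdots a_1$ is a reduced word. Put
$$h_i=\max(j,\operatorname{ht}a_1,\dots,\operatorname{ht}a_i),\qquad h(z)=h_m.$$
Let $A$ consist of the pairs for which $\operatorname{lv}a_i\le h_{i-1}$ for every $i$.

Let a letter $s$ fix $z$ if $\operatorname{lv}s>h(z)$, and otherwise multiply $y$ on the left. This defines a permutation of $A$. To see this, write $y=s^iy_0$, where $y_0$ does not begin with $s^{\pm1}$. If $\operatorname{lv}s\le h(j,y_0)$, all the pairs $(j,s^ry_0)$, $r\in\mathbb Z$, belong to $A$, and $s$ shifts them. Otherwise $i=0$ and $z$ is fixed. The same rule describes the action of $s^{-1}$.

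The set $\{h<k\}$ is invariant under $F_{k-1}$ and is fixed pointwise by letters of level at least $k$. Hence $N_{k-1}$ fixes it pointwise. The action therefore extends continuously to $\bar F$.

Choose a dense sequence $(v_j)$ in $C(X,[0,1])$, and put
$$\chi(z)=\max\Big(0,\ 1-\sum_{i=1}^m54^{-h_i}\Big),\qquad f_z=\chi(z)\,\pi(y)v_j.$$
The family $(f_z)$ includes every $v_j$. Only finitely many $z$ with $h(z)<k$ have $\chi(z)>0$, and their functions depend only on $\pi|F_{k-1}$. By shrinking $U_k$ for $k\ge1$, we can therefore arrange that
$$\|\pi(u)f_z-f_z\|_\infty\le6^{-k}\qquad(u\text{ $k$-basic},\ h(z)<k).\tag{7}$$
If $a=s^{\pm1}$ acts on $z$ by left multiplication, then
$$\|f_{az}-\pi(a)f_z\|_\infty\le|\chi(az)-\chi(z)|\le54^{-h(z)}.\tag{8}$$

Let $\nu(\sigma)$ and $\nu_\infty(\sigma)$ be the supremum and the upper limit of the errors in (6). Both are subadditive and invariant under inversion.

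For a letter $s$, (8) makes the error small when $h(z)$ is large. When $h(z)$ is bounded, both $f_z$ and $f_{sz}$ vanish for all but finitely many $z$. Thus $\nu_\infty$ vanishes on $F$.

Let $u$ be $k$-basic, with $k\ge1$. It fixes $\{h<k\}$ pointwise, and there (7) bounds its error by $6^{-k}$. Each of its at most $2\cdot3^k+1\le9^k$ letters preserves $\{h\ge k\}$ and acts on that set by left multiplication. There (8) bounds its error by $9^k54^{-k}=6^{-k}$.

By (4), $\nu(w)\le2^{-m}$ whenever $w\in F$ and $\|w\|_{(3)}<3^{-m}$. Each individual error is continuous in $\sigma$, so the same bound holds throughout this open ball of $\Lambda_3$. Every $\sigma\in\Lambda_3$ is the product of an element of $F$ and an element of this ball. Hence $\nu_\infty(\sigma)\le2^{-m}$ for every $m$. ∎

## 7. Continua in three-space

**Proposition 10.** There is a Borel map $x\mapsto M_x$ from $X$ to nowhere dense continua in $\mathbb R^3$ such that:

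1. If $x'\in Gx$, an orientation-preserving homeomorphism of $\mathbb R^3$ carries $M_x$ to $M_{x'}$.
2. If $M_x$ and $M_{x'}$ are homeomorphic, then $x'\in Gx$.

*Proof.* Put $D=Y\sqcup A$, and regard $\bar F$ as a closed subgroup of $\operatorname{Sym}(D)$. Enumerate its orbits on ordered pairs of distinct points as $R_2,R_3,\dots$.

A permutation $\rho$ mapping every $R_n$ into itself belongs to $\bar F$. Indeed, given a finite $D'\subset D$, choose $k$ such that $o_k\notin D'$ and $\bar N_k$ fixes $D'$ pointwise. For each $d\in D'$, some element of $\bar F$ agrees with $\rho$ on $(o_k,d)$. These elements lie in one left coset of $\bar N_k$, so each agrees with $\rho$ on all of $D'$.

Consider the Boolean algebra of subsets of $D$ generated by the singletons and the sets
$$\{y\in Y_k:d_k(u,y)-d_k(v,y)=i\}\qquad(k\in\mathbb N,\ u,v\in Y_k,\ i\in\mathbb Z).$$
It is countable and $\bar F$-invariant. Its Stone space $Z$ is a zero-dimensional metrizable compactification of $D$, whose isolated points are exactly $D$. It is the one-point compactification of $A\sqcup\bigsqcup_k\overline{Y_k}$. Call the added point $\infty$. Elements of $\bar F$ extend to homeomorphisms of $Z$ fixing $\infty$.

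Define $\varphi_x:D\to\mathbb R$ by
$$\varphi_x(y)=2^{-k}d_k(o_k,y)\quad(y\in Y_k),\qquad\varphi_x(z)=f_z(x)\quad(z\in A).$$

*The continuum.* Embed $Z$ in the interior of the unit disc $\mathbb D$. Choose a null family of round discs $\Delta_d$, centred at the points $d\in D$. Require that their doubles be disjoint, lie in $\operatorname{int}\mathbb D$, and meet $Z$ only in their centres.

Let $\mathcal C\subset[0,1]$ be the Cantor set. Label its bounded complementary intervals, its *gaps*, by ordered pairs of distinct elements of $D$, so that every label occurs between any two gaps. Fix an increasing homeomorphism $\vartheta:\mathbb R\to(1,2)$. Let $M_x$ be the union of the following sets:

- the *large discs* $\mathbb D\times\{c\}$, for $c\in\mathcal C$;
- the segments $L_d=\{d\}\times[0,\vartheta(\varphi_x(d))]$ for $d\in D$, and $L_z=\{z\}\times[0,2]$ for $z\in Z\setminus D$;
- for each gap labelled $(d,d')\in R_n$, one *small disc* $\Delta_d\times\{r\}$ at the midpoint of the gap, and $n$ small discs $\Delta_{d'}\times\{r\}$ at the heights dividing the gap into $n+1$ equal parts.

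This set is compact, connected and nowhere dense. It depends on $x$ in a Borel way.

*Proof of (1).* Choose $\sigma\in\Lambda_2$ with $\pi(\sigma)x=x'$, and put $\beta(d)=\varphi_{x'}(\sigma d)-\varphi_x(d)$. On $Y_k$,
$$\beta(y)=2^{-k}\big(d_k(\sigma^{-1}o_k,y)-d_k(o_k,y)\big).$$
This function takes finitely many values and extends continuously to $\overline{Y_k}$. Its absolute value is at most $2^{-k}\ell_k(\sigma)$, which tends to zero. On $A$, the function $\beta$ tends to zero by (6). Hence $\beta$ extends continuously to $Z$, and then to $\mathbb R^2$.

Every homeomorphism between compact totally disconnected subsets of an open disc extends to a compactly supported homeomorphism of that disc; see [M, Chapter 13]. With Lemma 1, this gives a plane homeomorphism $\Phi$, supported in $\mathbb D$, that extends $\sigma|Z$ and maps each $\Delta_d$ onto $\Delta_{\sigma d}$.

A back-and-forth argument gives an order automorphism of the set of gaps that changes each label $(d,d')$ to $(\sigma d,\sigma d')$. It extends to a homeomorphism $\psi$ of $[0,1]$ that is affine on each gap. The required homeomorphism is
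$$(z,r)\longmapsto\begin{cases}(\Phi z,\psi(r))&0\le r\le1,\\(\Phi z,\vartheta(\vartheta^{-1}(r)+\beta(z)))&1<r<2,\\(\Phi z,r)&\text{otherwise.}\end{cases}$$

*Proof of (2).* Every 2-cell in $M_x$ is horizontal. Otherwise its heights would include an interval containing no disc height, and an open part of the cell would lie in $Z\times\mathbb R$, which is impossible.

Therefore the large and small discs are the components of the union of all 2-cells. The segments $L_z$ are the components of the closure of the remainder. The large discs are those meeting more than one segment. The bottom endpoint of a segment is the endpoint lying in a large disc.

It follows that a homeomorphism $M_x\to M_{x'}$ maps $L_z$ to $L'_{\rho z}$, top to top, for a homeomorphism $\rho$ of $Z$. It preserves the order of the large discs, so it matches gaps with gaps. It also preserves the number of small discs on each segment within each gap. Thus $\rho$ preserves every $R_n$, and so it is induced by some $\sigma\in\bar F$.

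The tops of the segments $L_{o_k}$ converge to $(\infty,\vartheta(0))$, which is not an endpoint of $L_\infty$. Their images have heights $\vartheta(2^{-k}\ell_k(\sigma))$, so these heights converge to a number less than 2. Hence $\ell_k(\sigma)=O(2^k)$, and $\sigma\in\Lambda_3$. Put $g=\pi(\sigma)$.

Suppose $g^{-1}x'\ne x$. By density, there are distinct $z_i\in A$ such that $f_{z_i}(x)\to0$, while $f_{z_i}(g^{-1}x')$ has both 0 and 1 as limit points. The tops of the $L_{z_i}$ converge. By (6),
$$f_{\sigma z_i}(x')-f_{z_i}(g^{-1}x')\to0,$$
so their images do not converge. This contradiction gives $x'=gx$. ∎

Every orbit relation reduces to one on a compact $G$-space. Proposition 10 therefore gives the lower bounds for continua in Theorem B. Ambient homeomorphism is itself an orbit relation, and homeomorphism of compacta reduces to one [Z].

## 8. Knotted spheres

Fix $n\ge3$, and regard $M_x\subset\mathbb R^3\subset\mathbb R^n\subset\mathbb R^{n+2}$. We construct an $n$-knot from whose singular set $M_x$ can be recovered.

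We use the singularities of Fox and Milnor [FM]. Take a smooth knot $S^{n-1}\subset S^{n+1}$ that has nonabelian group and is concordant to the unknot. An example is the connected sum of an iterated spun trefoil with its concordance inverse. Cone this knot off, and surround the cone by the concordance. This gives a properly embedded $n$-cell
$$P\subset B^n\times\mathbb D$$
that agrees with $B^n\times\{0\}$ near the boundary. It is locally flat except at its cone point, which we place at the origin. It is not locally flat there, because the local fundamental group of its complement is nonabelian.

Put
$$T_x=\bigcup_{m\ge1}\{a\in4^{-m}\mathbb Z^n:2^{-m}\le\operatorname{dist}(a,M_x)<2^{1-m}\}.$$
Each set in this union is finite. The set $T_x$ has the following property.

> **(9)** For every $b\in\mathbb R^n\setminus M_x$, the open ball about $b$ of radius $\operatorname{dist}(b,M_x)$ contains infinitely many points of $T_x$.

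To see this, follow a shortest segment from $b$ to $M_x$. For large $m$, take the point at distance $\frac32\,2^{-m}$ from its end and round it to $4^{-m}\mathbb Z^n$.

Since $M_x$ is nowhere dense, (9) shows that the set of accumulation points of $T_x$ is exactly $M_x$.

For $a\in T_x$, let $B_a\subset\mathbb R^n$ be the closed ball about $a$ of radius
$$r_a=\tfrac1{10}\operatorname{dist}\big(a,(T_x\cup M_x)\setminus\{a\}\big).$$
In $\mathbb R^n\cup\{\infty\}$, replace each $B_a$ by the homothetic copy of $P$ in $B_a\times r_a\mathbb D$. These cylinders are disjoint and form a null family. So the result is an $n$-knot $\Sigma_x$, and it depends on $x$ in a Borel way.

The set where $\Sigma_x$ is not locally flat is closed. It therefore equals $T_x\cup M_x$, whose derived set is $M_x$. Thus $\Sigma_x\approx_n\Sigma_{x'}$ implies that $M_x$ and $M_{x'}$ are homeomorphic, and hence that $x'\in Gx$.

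Conversely, suppose $x'\in Gx$. Proposition 10 gives an orientation-preserving homeomorphism $\Psi$ of $\mathbb R^n$ with $\Psi M_x=M_{x'}$. After small pushes, we may assume that $\Psi T_x$ and $T_{x'}$ are disjoint.

Put $\Omega=\mathbb R^n\setminus M_{x'}$. By (9) and uniform continuity on compact sets, each $b\in\Omega$ has a connected open neighbourhood $U_b\subset\Omega$ containing infinitely many points of both $\Psi T_x$ and $T_{x'}$, with $\operatorname{diam}U_b\to0$ as $b$ approaches $M_{x'}$.

Enumerate $\Psi T_x\cup T_{x'}$. Repeatedly take the first unmatched point $b$ and join it to an unmatched point of the other set by a polygonal arc in $U_b$. Since $n\ge3$, the arc can avoid the finitely many earlier arcs and all other points of the two sets. The resulting arcs form a null, locally finite family in $\Omega$. Pushing along them, we may assume $\Psi T_x=T_{x'}$.

By Lemma 1, we may also assume that $\Psi$ maps each $B_a$ onto the corresponding ball $B'_{a'}$ by a homothety, where $a'=\Psi a$. Write $r'_{a'}$ for the radius of that ball. Follow $\Psi\times\mathrm{id}_{\mathbb R^2}$ by homeomorphisms that fix $\mathbb R^n$ and multiply the normal coordinate by $r'_{a'}/r_a$ on $B'_{a'}\times r_a\mathbb D$. These can be supported in the null family of disjoint sets
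$$2B'_{a'}\times2\max(r_a,r'_{a'})\mathbb D.$$

The resulting homeomorphism preserves $\mathbb R^n$ and maps each cylinder onto the corresponding cylinder by a homothety. Its extension to $S^{n+2}$ carries $\Sigma_x$ to $\Sigma_{x'}$.

Thus every orbit relation reduces to $\approx_n$. Since $\approx_n$ is induced by the Polish group $\operatorname{Homeo}(S^{n+2})$, it is complete. This proves **Theorem B**. ∎
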